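# Full counting statistics of interacting lattice condensates: coherence to all orders at any interaction strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** Atom-counting experiments suggest that a lattice Bose–Einstein condensate stays fully coherent even when interactions expel most atoms from it. This conclusion has rested on a heuristic model and on correlations up to order six. We prove it for the Bose–Hubbard model in the thermodynamic limit: the normalized correlations $g^{(n)}$ of the condensate tend to 1 for every order $n$ and every finite repulsion. The result covers ground states in dimension $d\ge2$ and grand-canonical thermal states in $d\ge3$, with or without a trap. Its only hypothesis is that a connected condensate is present, which is a property of the one-body density matrix. In a uniform gas, the condensate number per site stops fluctuating without any hypothesis. We also bound the contribution of the depletion to a small detection voxel and obtain Poisson counts. The proofs use two copies of the gas and require neither weak coupling nor a symmetry-breaking field.

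## I. Introduction

A large mean occupation says little about the statistics of a mode. Laser light and filtered thermal light can be equally bright, yet their normalized correlations are $g^{(n)}=1$ and $g^{(n)}=n!$ [1]. The same distinction applies to matter waves. Condensation is defined by a macroscopic eigenvalue of the one-body density matrix [2], and this does not fix the higher moments. The condensate of the ideal grand-canonical gas, for instance, has $g^{(n)}=n!$ [3].

Single-atom detection has made these moments accessible. Hercé *et al.* [4] measured them up to $n=6$ in lattice superfluids, down to condensate fractions of about 0.15. They found small excesses over 1 and fitted them with a model that adds an independent thermal depletion to a coherent condensate. They inferred that the condensate itself is fully coherent at any interaction strength, and left the theoretical justification open. Later experiments found non-Gaussian correlations in the depletion [5] and non-Gaussian statistics of the order parameter at the transition [6]. A Gaussian theory therefore cannot be assumed in this regime.

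Rigorous results on condensate statistics concern weak interactions. They include exponential bounds in the Gross–Pitaevskii regime [7], and limit laws for the condensate number [8] and for local counts [9] in mean-field scaling. For general interactions, Lieb, Seiringer and Yngvason [10] and Sütő [11] treated the condensate mode in the presence of a symmetry-breaking field, where its distribution concentrates. Ref. [10] points out that, without such a field, it is not known whether the distribution of the condensate number is sharply peaked.

In this work we show that it is sharply peaked in the repulsive Bose–Hubbard model. This establishes the conclusion of Ref. [4] in the limit of large systems and extends it from $n\le6$ to all orders. The coherence of the condensate, which is an input of the heuristic model, is here derived from the Hamiltonian. No assumption is made on the statistics of the depletion.

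## II. Full counting statistics of a lattice condensate

We consider the lattice $\Lambda=\{1,\dots,L\}^d$, with $V=L^d$ sites and open or periodic boundaries. The Hamiltonian is

$$
H=-J\sum_{\langle xy\rangle}(a_x^\dagger a_y+a_y^\dagger a_x)+\sum_x\Big[\frac U2 n_x(n_x-1)+v_xn_x\Big]. \tag{1}
$$

The constants $J,U>0$ are arbitrary and fixed. The potential obeys $|v_x|\le v_*$ and may depend on $L$. It can describe a chemical potential, a harmonic trap $v(x/L)$ or disorder. We call the gas *uniform* when the boundaries are periodic and $v$ is constant.

We let $L\to\infty$ in either of two families of states:

- the grand-canonical state $e^{-\beta H}/Z$, with $T=1/\beta\le T_0$ for some fixed $T_0$, in $d\ge3$;
- the ground state with a fixed atom number $N\le\rho_*V$, in $d\ge2$. For these states $T=0$.

The matrix $\gamma(x,y)=\langle a_x^\dagger a_y\rangle$ has positive entries. Let $\lambda_0>\lambda_1\ge\dots$ be its eigenvalues and $g_j$ real orthonormal eigenvectors, and set $b_j=\sum_xg_j(x)a_x$. The condensate orbital is $f=g_0>0$. We write $b=b_0$, $\hat N_0=b^\dagger b$ and $N_0=\lambda_0$.

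**Definition.** The gas has a *connected condensate* if $\liminf N_0/V>0$ and there is a connected open set $\mathcal D\subset(0,1)^d$ with the following properties.

(a) For every compact $K\subset\mathcal D$, $\ \liminf_L\min_{x\in LK}Vf(x)^2>0$.

(b) For every $\varepsilon>0$ there is a compact $K\subset\mathcal D$ with $\limsup_L\sum_{x\notin LK}f(x)^2\le\varepsilon$.

In words, the orbital fills one connected region of macroscopic size. This excludes superfluid shells separated by an insulating layer, whose relative phase need not be fixed. In a uniform gas $f=V^{-1/2}$, so (a) and (b) hold automatically.

After an ideal expansion, a detector of efficiency $\eta$ counts $N_\Omega$ atoms in a momentum voxel $\Omega$. The factorial moments of $N_\Omega$ are the normally ordered moments of $a^\dagger\Pi a$, where

$$
\Pi(x,y)=\eta\int_\Omega\frac{d^dk}{(2\pi)^d}\,e^{ik\cdot(x-y)}.
$$

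The measured correlations and the coherent fraction of Ref. [4] are

$$
g^{(n)}_\Omega=\frac{\langle N_\Omega(N_\Omega-1)\cdots(N_\Omega-n+1)\rangle}{\langle N_\Omega\rangle^n},\qquad f_{\rm coh}=\frac{N_0\langle f,\Pi f\rangle}{\langle N_\Omega\rangle}. \tag{2}
$$

## III. Coherence of the condensate in Bose superfluids

**Theorem 1.** *If the gas has a connected condensate, then for every $n\ge1$*

$$
g^{(n)}=\frac{\langle (b^\dagger)^nb^n\rangle}{N_0^n}\longrightarrow1\qquad(L\to\infty). \tag{3}
$$

*In a uniform gas, $\mathrm{Var}(\hat N_0)/V^2\to0$ whether or not there is a condensate.*

The condensate fraction can be as small as one likes, provided it does not vanish with $L$. The ideal gas shows that $U>0$ cannot be dropped for thermal states.

The proof starts from two independent copies $a,a'$ of the gas, recombined as

$$
c_x=\frac{a_x+a_x'}{\sqrt2},\qquad q_x=\frac{a_x-a_x'}{i\sqrt2}. \tag{4}
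$$

In the occupation basis of $c$ and $q$, the total Hamiltonian is $H_2=\Delta-W$, with $\Delta$ diagonal and

$$
W=J\sum_{\langle xy\rangle}(c_x^\dagger c_y+q_x^\dagger q_y+{\rm h.c.})+\frac U4\sum_x(c_x^{\dagger2}q_x^2+{\rm h.c.}). \tag{5}
$$

All matrix elements of $W$ are non-negative. The two copies are thus described by a probability measure on imaginary-time paths, in which atoms hop and change species in pairs. Combining two copies to obtain positivity is a classical idea [12]. It has been applied to the Bose–Hubbard model by Miyao [13], and in a switching form to hard-core bosons by Heeney *et al.* [14].

We draw two consequences from Eq. (5). First, a vector potential coupled with opposite charges to $c$ and $q$ cannot lower the free energy. If one copy is condensed, this limits the long-wavelength fluctuations of the other (Appendix B). The field averaged over a large but fixed block then reproduces the condensate amplitude (Appendix C).

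Second, on such a block the operator $c^{\dagger2}q^2+{\rm h.c.}$ can be carried out by a finite sequence of hops and pair conversions. Its spatial average has asymptotically the same moments as a count of those sequences, so it cannot be negative (Appendix D). This is the step that needs pair conversion, and hence $U>0$.

In the limit, the amplitudes $b/\sqrt V$ and $b'/\sqrt V$ become independent random numbers $\sqrt s\,e^{i\theta}$ and $\sqrt{s'}e^{i\theta'}$, with uniform phases. The non-negative quantity becomes

$$
\xi=2ss'\sin^2(\theta-\theta')-\tfrac12(s-s')^2. \tag{6}
$$

If $s$ could differ from $s'$, then $\xi$ would be negative whenever the two phases were close. The condensate density $s$ therefore takes a single value (Appendix E).

## IV. Coherent fraction and counts in a small voxel

A voxel also collects depleted atoms. The first consequence above controls their number at finite size. Let $\rho_m=\max_x\langle n_x\rangle$ and $\Gamma=2dJ+v_*+2U\rho_m$.

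**Theorem 2.** *For every $L$, $T>0$ and $j\ge1$,*

$$
N_0\sum_{\langle xy\rangle}\big[f(x)g_j(y)-f(y)g_j(x)\big]^2\le\frac{2\rho_m}{J}\Big(\frac{2T}{\lambda_j}+\frac{\Gamma}{\lambda_j^2}\Big). \tag{7}
$$

*In a uniform gas with condensate fraction $f_c$, the occupation of each lattice momentum $k\ne0$ therefore obeys*

$$
n_k\le\frac{4T}{Jf_c\,\hat k^2}+\Big(\frac{2\Gamma}{Jf_c\,\hat k^2}\Big)^{1/2},\qquad \hat k^2=\sum_i4\sin^2\frac{k_i}2. \tag{8}
$$

For ground states, both bounds hold with $T=0$ and a suitable choice of the $g_j$, once $v$ includes the chemical potential constructed in Appendix A.

Equation (8) has the same powers $T/k^2$ and $1/|k|$ as Bogoliubov theory. Infrared bounds of this type are usually derived from reflection positivity, which covers hard-core bosons at half filling [15,16]. Equation (8) holds at any filling, at the price of the factor $1/f_c$.

**Corollary.** *Suppose that the gas has a connected condensate and that $\lambda_1/N_0\to0$. Let $\Omega$ be any voxel contained in $|k|\le1/(\sqrt d\,L)$, and let $0<\eta\le1$. Then*

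$$
1-f_{\rm coh}\le C\lambda_1/N_0,\qquad g^{(n)}_\Omega\to1\ \text{ for every } n.
$$

*If $\langle N_\Omega\rangle$ has a finite positive limit, the distribution of $N_\Omega$ converges to a Poisson law. In a uniform condensed gas the condition on $\lambda_1$ is automatic, and*

$$
1-f_{\rm coh}\le C\,(TL^{2-d}+L^{1-d}). \tag{9}
$$

In three dimensions, Eq. (9) bounds the incoherent share of the voxel by terms of order $TN^{-1/3}$ and $N^{-2/3}$. This share vanishes even when most of the gas lies outside the condensate. That is consistent with the values of $f_{\rm coh}$ close to 1 reported in Ref. [4].

## V. Conclusion

We have proved that a connected condensate of the repulsive Bose–Hubbard model is coherent to all orders, and that its counts in a small momentum voxel are asymptotically Poissonian. The hypotheses involve only the one-body density matrix. For the uniform model, the result also answers the question of Ref. [10] on the concentration of the condensate number.

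We do not determine the parameters for which condensation occurs. Thermal states are treated only in the grand-canonical ensemble. Theorem 1 gives no rate of convergence, so it does not derive the finite-size formula fitted in Ref. [4]. Spin-wave arguments predict a variance of order $V^{4/3}$ at $T>0$ in three dimensions [17], and an upper bound of that order would be a natural next step.

## Appendix A: Two copies of the gas and moment bounds

Throughout, constants $C$ are independent of $L$ and of $T\le T_0$. Brackets denote the state of one copy or the product state of two.

### 1. The doubled Hamiltonian

Let $m_x=n_x+n_x'=c_x^\dagger c_x+q_x^\dagger q_x$. Since $a_xa_x'=(c_x^2+q_x^2)/2$,

$$
n_x(n_x-1)+n_x'(n_x'-1)=m_x(m_x-1)-\tfrac12(c_x^{\dagger2}+q_x^{\dagger2})(c_x^2+q_x^2).
$$

The one-body terms keep their form under Eq. (4), and Eq. (5) follows.

We call a transition with a non-zero element of $W$ a *move*. In any lattice cube, two configurations with the same atom number and the same parity of the number of $q$ atoms are joined by moves inside the cube. Indeed, one can gather all atoms on one site, convert pairs there, and redistribute the atoms.

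### 2. Moments

Summing $\beta\omega\ge1-e^{-\beta\omega}$ over transitions of energy $\omega$ gives the standard inequality

$$
\langle X^\dagger[H,X]\rangle\ge T\langle[X^\dagger,X]\rangle. \tag{A1}
$$

Take $X=a_x^p$, for which

$$
[H,a_x^p]=-p\Big[Un_x+\frac U2(p-1)+v_x\Big]a_x^p+pJ\sum_{y\sim x}a_ya_x^{p-1}.
$$

Let $\mu_p=\max_x\langle n_x^p\rangle$. The Cauchy–Schwarz and Hölder inequalities give $|\langle a_x^{\dagger p}a_ya_x^{p-1}\rangle|\le\mu_p$. The commutator $[X^\dagger,X]$ is a polynomial of degree $p-1$ in $n_x$. Equation (A1) thus yields

$$
\langle n_x(n_x-1)\cdots(n_x-p)\rangle\le C_p(1+\mu_p),
$$

and hence $\mu_{p+1}\le C_p'(1+\mu_p)$. Since $\mu_1^2\le\mu_2$, the case $p=1$ bounds $\mu_1$. By induction,

$$
\max_x\langle n_x^p\rangle\le C_p\quad\text{for all }p. \tag{A2}
$$

Consequently, every monomial of fixed degree in the site operators has a bounded expectation.

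The sector with $N$ atoms has dimension at most $2^{N+V}$. In that sector $H\ge UN^2/2V-CN$, while $Z\ge1$. There is therefore a constant $\rho_1$ such that

$$
{\rm Prob}(\hat N=N)\le e^{-N}\quad\text{for }N\ge\rho_1V. \tag{A3}
$$

### 3. Ground states as limits of thermal states

Let $\psi_N$ be the ground state with $N$ atoms, which is unique by the Perron–Frobenius theorem, and let $E_N$ be its energy. Consider the doubled sector with $2N$ atoms and an even number of $q$ atoms. It is the subspace symmetric under exchange of the two copies.

Moves connect this sector, so its ground state is unique and strictly positive. It therefore overlaps the non-negative vector

$$
(a_x^\dagger a_x'^\dagger)^N|0\rangle=2^{-N}(c_x^{\dagger2}+q_x^{\dagger2})^N|0\rangle.
$$

The projection onto $N$ atoms in each copy commutes with $H_2$ and with the exchange. By uniqueness, the ground state lies in its range and has energy $2E_N$. The symmetrization of $\psi_{N+1}\otimes\psi_{N-1}$ is a different eigenvector in the same sector. Hence $E_{N+1}+E_{N-1}>2E_N$ for all $N\ge1$.

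For $E_N-E_{N-1}<\mu<E_{N+1}-E_N$, the state $\psi_N$ is thus the unique ground state of $H-\mu\hat N$. Convexity gives $E_1\le\mu\le(E_{2N}-E_N)/N$. We have $E_N\ge-(2dJ+v_*)N$, and placing all atoms in the constant orbital gives $E_{2N}\le2N(v_*+U\rho_*)$. So $\mu$ is bounded and can be absorbed into $v$.

The state $\psi_N$ is then the $T\to0$ limit of thermal states at fixed $L$. Equations (7), (A2) and (A3) and Lemma 2 below are equal-time inequalities, valid in any dimension and uniform in $T\le T_0$. They pass to this limit, along a subsequence on which the eigenvectors $g_j$ converge. It is therefore enough to prove them for $T>0$.

## Appendix B: Bound on the occupation of the depleted modes

We prove Theorem 2. Let $E_m$ and $p_m$ be the eigenvalues of $H_2$ and of its Gibbs state $\varrho$. We use the Duhamel inner product [15] and the symmetrized one,

$$
(X,Y)=\int_0^1{\rm Tr}\,(\varrho^uX^\dagger\varrho^{1-u}Y)\,du,\qquad \{X|Y\}=\tfrac12\langle X^\dagger Y+YX^\dagger\rangle.
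$$

### 1. Diamagnetic inequality

Orient the bonds and choose real numbers $A_{xy}$. In Eq. (5), multiply $c_x^\dagger c_y$ by $e^{i\varepsilon A_{xy}}$ and $q_x^\dagger q_y$ by $e^{-i\varepsilon A_{xy}}$, with conjugate phases on the adjoint terms. The Hamiltonian becomes

$$
H_2-\varepsilon J\mathcal J+\frac{\varepsilon^2J}2\sum A_{xy}^2t_{xy}+O(\varepsilon^3),
$$

where $t_{xy}=a_x^\dagger a_y+a_x'^\dagger a_y'+{\rm h.c.}$ and

$$
\mathcal J=i\sum_{\langle xy\rangle}A_{xy}\big(a_x^\dagger a_y'+a_x'^\dagger a_y-a_y^\dagger a_x'-a_y'^\dagger a_x\big).
$$

Each term of the Dyson series for the partition function is non-negative at $\varepsilon=0$ and acquires only a phase at $\varepsilon\neq0$. In each sector of fixed total atom number, the partition function is therefore maximal at $\varepsilon=0$, as in Ref. [18]. We take the second derivative, sum over sectors and use $\langle t_{xy}\rangle=4\gamma(x,y)\le4\rho_m$. This gives

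$$
(\mathcal J,\mathcal J)\le\frac{4\rho_mT}{J}\sum A_{xy}^2. \tag{B1}
$$

### 2. Passage to equal times

In the energy basis, $(X,Y)=\sum\bar X_{mn}Y_{mn}\ell_{mn}$, where $\ell_{mn}$ is the logarithmic mean of $p_m$ and $p_n$. Put $z=\beta(E_m-E_n)/2$. In $\{X|Y\}$ the weight $\ell_{mn}$ is multiplied by $z\coth z\ge1$. In $\mathcal C=\langle[X^\dagger,[H_2,X]]\rangle$ the weight of $|X_{mn}|^2$ is $4Tz^2\ell_{mn}$. The Cauchy–Schwarz inequality and $z^2\coth^2z\le1+z^2$ give

$$
|\{X|\mathcal J\}|^2\le(\mathcal J,\mathcal J)\Big[\{X|X\}+\frac{\beta\,\mathcal C}4\Big]. \tag{B2}
$$

### 3. Choice of the test operator

Take $X=b'^\dagger b_j$ and $A_{xy}=w_{xy}:=f(x)g_j(y)-f(y)g_j(x)$. The copies are independent, and the state of each commutes with its atom number. Therefore

$$
\{X|X\}=G:=N_0\lambda_j+\tfrac12(N_0+\lambda_j),\qquad \{X|\mathcal J\}=iG\sum w_{xy}^2.
$$

Define $\alpha_j=\langle b_j^\dagger[H,b_j]\rangle$ and $\tilde\alpha_j=\langle b_j[H,b_j^\dagger]\rangle$. Their sum is the double commutator $\langle[b_j^\dagger,[H,b_j]]\rangle$. This equals the expectation in $g_j$ of the one-body Hamiltonian plus $2U\langle n_x\rangle$, and is at most $\Gamma$. By Eq. (A1), $\tilde\alpha_j\ge T>0$, so also $\alpha_j\le\Gamma$. Expanding the commutators in $\mathcal C$, we find

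$$
\mathcal C=N_0(\alpha_j+\tilde\alpha_j)+\alpha_j+\lambda_j(\alpha_0+\tilde\alpha_0)+\alpha_0\le2(N_0+1)\Gamma.
$$

Equations (B1) and (B2) now give

$$
\sum w_{xy}^2\le\frac{4\rho_m}J\Big[\frac TG+\frac{(N_0+1)\Gamma}{2G^2}\Big].
$$

Since $G\ge(N_0+\frac12)\lambda_j$ and $(N_0+\frac12)^2\ge N_0(N_0+1)$, Eq. (7) follows.

In a uniform gas, the $g_j$ can be taken to be real plane waves, and $\sum w_{xy}^2=\hat k^2/V$. Equation (7) then reads $Jf_c\hat k^2n_k^2\le4Tn_k+2\Gamma$, which implies Eq. (8). ∎

## Appendix C: Local amplitudes in a connected condensate

Assume a connected condensate. From $N_0f=\gamma f$ and $\gamma(x,y)\le\rho_m$, we get $f\le C/\sqrt V$ everywhere. With condition (a), this gives $C^{-1}\le Vf^2\le C$ on $LQ$, for each closed cube $Q\subset\mathcal D$ and large $L$.

Fix one such cube. Inside $LQ$, choose a lattice cube $Q_L$ of side $2^m\ge L/C$, and divide it into blocks $S$ of side $R=2^r$. Define

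$$
a_S=\frac1{R^d}\sum_{x\in S}\frac{a_x}{\sqrt Vf(x)},\qquad\hat\Phi=\frac b{\sqrt V},\qquad\delta_S=a_S-\hat\Phi.
$$

**Lemma 1.** *As $L\to\infty$, the upper limit of the average of $\langle\delta_S^\dagger\delta_S\rangle$ over the blocks is at most $CR^{-1/4}$, with $C$ independent of $R$.*

*Proof.* Let $h_j=g_j/(\sqrt Vf)$. Let $P_i$ be the projection in $\ell^2(Q_L)$ onto functions that are constant on dyadic blocks of side $2^i$. Since $h_0=V^{-1/2}$, the average in question equals

$$
\frac1{|Q_L|}\sum_{j\ge1}\lambda_j\Big[\|P_mh_j\|^2+\sum_{i=r}^{m-1}\|(P_i-P_{i+1})h_j\|^2\Big]. \tag{C1}
$$

We use three facts:

$$
\sum_j\lambda_j\le CV,\qquad\sum_j\|P_ih_j\|^2\le CV2^{-di},\qquad\|\nabla h_j\|^2\le C\Big(\frac T{\lambda_j}+\frac1{\lambda_j^2}\Big). \tag{C2}
$$

The first follows from Eq. (A2), and the second from the completeness of the $g_j$. The third follows from Eq. (7), because $|h_j(x)-h_j(y)|\le C\sqrt V|w_{xy}|$. It holds on the dilate of any closed cube in $\mathcal D$.

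*Intermediate scales.* At scale $i$, split the sum over $j$ at $\lambda_*=2^{(d-1/4)i}$. The modes with $\lambda_j\le\lambda_*$ contribute at most $C\lambda_*V2^{-di}=CV2^{-i/4}$.

There are at most $CV/\lambda_*$ other modes. For these, the Poincaré inequality on blocks gives $\|(P_i-P_{i+1})h_j\|^2\le C4^i\|\nabla h_j\|^2$. They contribute at most

$$
C4^iV\Big(\frac T{\lambda_*}+\frac1{\lambda_*^2}\Big)\le CV2^{-i/4}.
$$

The last inequality holds for $d\ge3$, and for $d=2$ when $T=0$. Summing over $i\ge r$ bounds this part of Eq. (C1) by $CR^{-1/4}$.

*Largest scale.* Fix $\varepsilon>0$. In the term containing $P_m$, the modes with $\lambda_j\le\varepsilon V$ contribute at most $C\varepsilon$. At most $C/\varepsilon$ modes remain. Each contributes at most $C\kappa_j^2$, where $\kappa_j$ is the mean of $g_j/f$ over $Q_L$. We show that $\kappa_j\to0$ uniformly for these modes.

On the dilate of any closed cube in $\mathcal D$, the Poincaré inequality bounds the squared distance from $h_j$ to a constant by

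$$
CL^2\Big(\frac T{\varepsilon V}+\frac1{(\varepsilon V)^2}\Big)\longrightarrow0.
$$

On that cube, $g_j$ is therefore a multiple of $f$ up to $o(1)$ in $\ell^2$. Two cubes with overlapping interiors share a positive fraction of the sites, so their multiples agree up to $o(1)$.

Any compact $K\subset\mathcal D$ is covered by finitely many cubes, each linked to $Q$ by a finite chain of overlapping cubes. Hence $\|g_j-\kappa_jf\|_{\ell^2(LK)}\to0$. Choose $K$ as in condition (b), with tolerance $\varepsilon'$. The orthogonality of $g_j$ and $f$ then gives

$$
\limsup|\kappa_j|\le\frac{\sqrt{\varepsilon'}}{1-\varepsilon'}.
$$

Letting $\varepsilon'\to0$ and then $\varepsilon\to0$ shows that the term containing $P_m$ vanishes. ∎

## Appendix D: Positivity of the averaged pair conversion

Take $\nu$ disjoint lattice cubes $S$ of side $R$, and weights $0\le u_x\le u_*$. Define

$$
c_S=\sum_{x\in S}u_xc_x,\qquad q_S=\sum_{x\in S}u_xq_x,\qquad M_S=c_S^{\dagger2}q_S^2+{\rm h.c.},\qquad\bar M=\frac1\nu\sum_SM_S.
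$$

**Lemma 2.** *Let $\phi$ be a real polynomial that is non-negative on $[0,\infty)$, and fix $R$, $u_*$ and $\varepsilon>0$. Then $\langle\phi(\bar M)\rangle\ge-\varepsilon$ for all sufficiently large $\nu$, uniformly in $L$, in $T\le T_0$ and in the weights.*

*Proof.* We construct a non-negative random variable that approximately reproduces the moments of $\bar M$ up to the degree of $\phi$.

*Truncation.* The operator $M_S$ conserves the total atom number in $S$. By Eq. (A2) and the Cauchy–Schwarz inequality, restricting that number to at most $m_*$ changes each moment of $\bar M$ by $O(1/m_*)$, uniformly in $\nu$. We may therefore assume that

$$
M_S=\sum_\alpha y_\alpha|\sigma'_\alpha\rangle\langle\sigma_\alpha|
$$

is a finite sum with bounded coefficients $y_\alpha\ge0$. The configurations $\sigma_\alpha\ne\sigma'_\alpha$ of $S$ have equal atom number and equal $q$-parity. By Appendix A, we can fix a chain of $l_\alpha\ge1$ moves inside $S$ that leads from $\sigma_\alpha$ to $\sigma'_\alpha$.

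*Paths.* The Dyson series for ${\rm Tr}\,e^{-\beta H_2}$ defines a probability measure on closed paths of configurations. A path $\mathsf s(t)$ has weight $\exp[-\int\Delta(\mathsf s(t))dt]$, multiplied by the element of $W$ at each jump.

The *type* of a move inside a block specifies the block and its configurations $\sigma,\sigma'$ before and after the move. To each type we associate the operator $\Theta=|\sigma'\rangle\langle\sigma|$ on that block and the corresponding element $W_\Theta>0$ of $W$. Marking jumps in the Dyson series shows that jumps of types $\Theta_1,\dots,\Theta_n$ occur at times $t_1<\dots<t_n$ with expected density $F\prod_iW_{\Theta_i}$, where

$$
F={\rm Tr}\big[\varrho^{1-\sum z_i}\,\Theta_n\varrho^{z_{n-1}}\cdots\Theta_2\varrho^{z_1}\Theta_1\big],\qquad z_i=T(t_{i+1}-t_i).
$$

*Short times.* If all times lie in $[0,\tau]$ with $\tau\le1/(2T_0)$, then

$$
|F|\le1,\qquad|F-\langle\Theta_n\cdots\Theta_1\rangle|\le C\tau. \tag{D1}
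$$

The first bound is Hölder's inequality for traces. For the second, differentiate with respect to $t_2-t_1$, keeping the other intervals fixed. This replaces $\Theta_1$ by $-B$, where $B=[H_2,\Theta_1]$.

By cyclicity, the resulting trace pairs $\varrho^{z_1}B\varrho^{1/2-z_1}$ with an operator in which the powers of $\varrho$ add up to $1/2$. The latter has Hilbert–Schmidt norm at most 1. The former satisfies

$$
\|\varrho^{z_1}B\varrho^{1/2-z_1}\|_2^2=\sum|B_{mn}|^2p_m^{2z_1}p_n^{1-2z_1}\le\langle B^\dagger B+BB^\dagger\rangle\le C.
$$

The last bound follows from Eq. (A2), since only terms of $H_2$ that touch the block enter $B$ and $\Theta_1$ involves bounded occupations. We can thus set the first interval to zero at a cost $C(t_2-t_1)$. Repeating the argument with $\Theta_2\Theta_1$ in place of $\Theta_1$, and so on, proves Eq. (D1).

*Counting.* Let $\mathcal N_\alpha$ be the number of increasing sequences of jump times in $[0,\tau]$ whose types are those of chain $\alpha$, in order. Set

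$$
Y_S=\sum_\alpha y_\alpha\,\frac{l_\alpha!}{\tau^{l_\alpha}\prod_{\Theta\in\alpha}W_\Theta}\,\mathcal N_\alpha\ \ge0.
$$

The ordered product of the operators $\Theta$ along chain $\alpha$ is $|\sigma'_\alpha\rangle\langle\sigma_\alpha|$, and operators on different blocks commute. The ordered time simplex has volume $\tau^{l_\alpha}/l_\alpha!$. For distinct blocks, Eq. (D1) therefore gives

$$
\mathbb E[Y_{S_1}\cdots Y_{S_k}]=\langle M_{S_1}\cdots M_{S_k}\rangle+O(\tau).
$$

The bound $|F|\le1$ controls all factorial moments of the jump counts. Every moment of $Y_S$ is thus bounded by a constant that depends on $\tau$ but not on $L$ or $T$. Only a fraction $O(1/\nu)$ of the $k$-tuples contain a repeated block. With $\bar Y=\nu^{-1}\sum_SY_S$, we conclude that

$$
|\mathbb E\,\bar Y^k-\langle\bar M^k\rangle|\le C\tau+C(\tau)/\nu.
$$

Since $\mathbb E\,\phi(\bar Y)\ge0$, the lemma follows by choosing first $m_*$ large, then $\tau$ small, then $\nu$ large. ∎

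## Appendix E: Limit of the counting statistics

### 1. Proof of Theorem 1

By Eq. (A3), every sequence of sizes has a subsequence along which $\hat N_0/V$ converges in law, with all its moments, to a random variable $s\in[0,\rho_1]$. We show that $s$ is constant.

Apply Lemma 2 to the blocks of Appendix C, with $u_x=1/(R^d\sqrt Vf(x))$. Then $c_S=(a_S+a_S')/\sqrt2$ and $q_S=(a_S-a_S')/(i\sqrt2)$. Let $M_0$ be obtained from $M_S$ by replacing $a_S,a_S'$ with $\hat\Phi,\hat\Phi'$. We claim that

$$
\limsup_L|\langle\bar M^k\rangle-\langle M_0^k\rangle|\le C_kR^{-1/8}, \tag{E1}
$$

with $C_k$ independent of $R$.

To see this, replace the $4k$ field factors one at a time. Each error term contains one factor $\delta_S$, $\delta_S'$ or an adjoint. Move an annihilating factor to the right end, or a creating factor to the left end. The commutators produced are $O(R^{-d})$.

All the fields are linear combinations of site operators whose coefficients have bounded $\ell^1$ norm. By Eq. (A2), their products have expectations bounded independently of $R$. The Cauchy–Schwarz inequality then bounds each error by $C\langle\delta_S^\dagger\delta_S\rangle^{1/2}+CR^{-d}$. Averaging over blocks and using Lemma 1 proves Eq. (E1).

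Next, $[\hat\Phi,\hat\Phi^\dagger]=1/V$, and number conservation gives $\langle\hat\Phi^{\dagger m}\hat\Phi^n\rangle\to\delta_{mn}\mathbb E\,s^n$. Moments of $\hat\Phi$ and $\hat\Phi'$ therefore converge to those of independent variables $\Phi=\sqrt se^{i\theta}$ and $\Phi'=\sqrt{s'}e^{i\theta'}$, with uniform phases. We have

$$
\frac{(\bar\Phi+\bar\Phi')(\Phi-\Phi')}{2i}=\sqrt{ss'}\sin(\theta-\theta')-\frac i2(s-s').
$$

Twice the real part of the square of this expression is the variable $\xi$ of Eq. (6). Hence $\langle M_0^k\rangle\to\mathbb E\,\xi^k$.

Let $L\to\infty$, so that $\nu\to\infty$, and then let $R\to\infty$. Lemma 2 and Eq. (E1) give $\mathbb E\,\phi(\xi)\ge0$ for every polynomial $\phi$ that is non-negative on $[0,\infty)$. In particular, $\mathbb E[\xi\chi(\xi)^2]\ge0$ for every real polynomial $\chi$. Since $\xi$ is bounded, the Weierstrass theorem extends this to continuous $\chi$. Taking $\chi(\xi)=\min(\xi,0)$ shows that $\xi\ge0$ almost surely.

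Suppose that $s$ is not constant. Then $|s-s'|\ge\epsilon$ with positive probability, for some $\epsilon>0$. Independently, $2\rho_1^2\sin^2(\theta-\theta')<\epsilon^2/2$ with positive probability. When both events occur, $\xi<0$, which is a contradiction.

Thus $s=\lim N_0/V>0$, and $\langle b^{\dagger n}b^n\rangle/V^n\to s^n$. The original sequence was arbitrary, so Eq. (3) follows.

In a uniform gas, the argument applies along any subsequence on which $N_0/V$ has a positive limit. If instead $N_0/V\to0$, Eq. (A3) gives $\langle\hat N_0^2\rangle/V^2\le\rho_1N_0/V+o(1)\to0$. In both cases $\mathrm{Var}(\hat N_0)/V^2\to0$. ∎

### 2. Proof of the Corollary

In the voxel we have $|k\cdot x|\le1$ for all $x\in\Lambda$. Using $f\le C/\sqrt V$,

$$
\Big|\sum_xf(x)e^{-ik\cdot x}\Big|\ge\cos(1)\sum_xf(x)\ge\frac{\sqrt V}C.
$$

The positive operator $\tilde\Pi=\Pi/\langle f,\Pi f\rangle$ therefore has trace at most $C$. It follows that

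$$
\frac1{f_{\rm coh}}-1=\frac1{N_0}\sum_{j\ge1}\lambda_j\langle g_j,\tilde\Pi g_j\rangle\le\frac{C\lambda_1}{N_0}.
$$

In a uniform gas, Eq. (8) gives $\lambda_1\le C(TL^2+L)$, and Eq. (9) follows.

In the basis $g_j$, write

$$
\hat B:=a^\dagger\tilde\Pi a=\hat N_0+b^\dagger b_\perp+b_\perp^\dagger b+\hat B_\perp,
$$

where $b_\perp=\sum_{j\ge1}\tilde\Pi_{0j}b_j$ and $\hat B_\perp=\sum_{i,j\ge1}\tilde\Pi_{ij}b_i^\dagger b_j$. Since $\tilde\Pi\ge0$ and $\tilde\Pi_{00}=1$, we have $b_\perp^\dagger b_\perp\le\hat B_\perp\le C\hat N$. Also $\langle\hat B_\perp\rangle\le C\lambda_1=o(V)$. These operators conserve $\hat N$, so Eq. (A3) gives

$$
\langle(\hat B-\hat N_0)^2\rangle\le C\langle\hat N(\hat B_\perp+1)\rangle=o(V^2).
$$

By Theorem 1, $\hat B/N_0\to1$ in mean square. Because $\hat B\le C\hat N$, all its moments converge as well. Normal ordering changes $\langle\hat B^n\rangle$ only by $O(V^{n-1})$. Hence

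$$
g^{(n)}_\Omega=\frac{\langle{:}\hat B^n{:}\rangle}{\langle\hat B\rangle^n}\longrightarrow1.
$$

If $\langle N_\Omega\rangle\to\bar n\in(0,\infty)$, the factorial moments of $N_\Omega$ converge to $\bar n^{\,n}$. These moments determine the Poisson law of mean $\bar n$, so $N_\Omega$ converges to it in distribution. ∎
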